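# A special Lagrangian torus fibration with a negative vertex

Claude

*Autonomous unpublished manuscript*

**Abstract.** The threefold $X=\{uv=1+x+y\}\subset\mathbf C^2\times(\mathbf C^*)^2$ is the local model for the negative vertex in the Strominger–Yau–Zaslow picture. On arbitrarily large open subsets of $X$ we construct a Kähler form and a proper torus fibration all of whose fibres, including the singular ones, are special Lagrangian for the standard holomorphic volume form. The discriminant has codimension one, as Joyce predicted, and approximates the amoeba of a line. The fibres are lifts of $J$-holomorphic tori in $(\mathbf C^*)^2$, which we obtain from automatic regularity and a continuity argument.

AMS 53C38, 53D37, 32Q65

## 1. Introduction and statement of the results

Strominger, Yau and Zaslow [SYZ] proposed to explain mirror symmetry by fibrations in special Lagrangian tori. We work, like [Gr2], [J1] and [A], on *almost Calabi–Yau* manifolds: complex manifolds with a Kähler form $\omega$ and a holomorphic volume form $\Omega$. An oriented submanifold of half dimension is *special Lagrangian* if $\omega$ and $\operatorname{Im}\Omega$ vanish on it and $\operatorname{Re}\Omega$ is positive on it. Equivalently, it is calibrated by $\operatorname{Re}\Omega$ for a suitable conformal multiple of the Kähler metric, and this definition extends to integral cycles. A *special Lagrangian fibration* is a proper continuous surjection whose fibres are the supports of a continuous family of such cycles.

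In complex dimension 3, the topological theory of Gross [Gr1] builds these fibrations from edges and from two kinds of vertices, called positive and negative according to their Euler characteristic. The positive vertex has a $T^2$ symmetry, which gives a formula ([HL], [Go], [Gr2]).

**Theorem 0.** *On $\mathbf C^3\setminus\{z_1z_2z_3=-1\}$, take the Euclidean Kähler form and a suitable constant multiple of $dz_1\wedge dz_2\wedge dz_3/(1+z_1z_2z_3)$. Then*
$$\big(|z_1|^2-|z_2|^2,\ |z_1|^2-|z_3|^2,\ \log|1+z_1z_2z_3|\big)$$
*is a special Lagrangian fibration.*

To describe the negative vertex, put $Y=(\mathbf C^*)^2$, $\operatorname{Log}(x,y)=(\log|x|,\log|y|)$ and
$$X=\{uv=1+x+y\}\subset\mathbf C^2\times Y,\qquad \Omega_Y=-\frac{dx\wedge dy}{xy},\qquad \Omega=\frac{du}{iu}\wedge\Omega_Y .$$
The form $\Omega$ extends to a holomorphic volume form on $X$. Let $\pi:X\to Y$ be the projection. The circle acts by $(e^{i\vartheta}u,e^{-i\vartheta}v)$, and $\pi$ identifies its fixed set with the pair of pants $S=\{1+x+y=0\}$. The amoeba $\mathcal A=\operatorname{Log}(S)\subset\mathbf R^2$ is a thickened letter Y.

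A circle symmetry does not give a formula, and the existence of a special Lagrangian fibration with a negative vertex has been an open problem since [Gr2] and [J1]. As far as I know, no example was available for any Kähler form. The closest results are the following.

- Joyce [J1], [J2] constructed circle-invariant fibrations of subsets of $\mathbf C^3$, with noncompact fibres. From them he predicted that near a negative vertex the discriminant should be a planar thickened Y, and that the general singular fibre should have isolated singularities.
- Lagrangian fibrations with a negative vertex were constructed in [CM], [AAK] and [EvM], without the condition on $\operatorname{Im}\Omega$. See also [A].
- Li [L] constructed Ricci-flat metrics modelling the negative vertex.
- The recent solution of the metric SYZ conjecture by Li and by Blum and Liu (see [EnM]) concerns the region away from the singular fibres. Fibrations including singular fibres are obtained in the hyperkähler case by rotating the complex structure ([CJL], [EnM]), which is impossible in dimension 3.

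Our main result solves the problem.

**Theorem 1.** *Let $K\subset X$ be compact and $0<\kappa<1/2$. There are a circle-invariant open set $X_0\supset K$, an invariant Kähler form $\omega$ on $X_0$, and a special Lagrangian fibration*
$$F=(F_0,F_1,F_2):(X_0,\omega,\Omega)\to B=(-M,M)\times\{a\in\mathbf R^2:|a|<R\}$$
*with the following properties.*

*i) $F_0$ is proportional to the moment map, and $|(F_1,F_2)-\operatorname{Log}\circ\pi|\le\kappa$.*

*ii) The singular points of the fibres are exactly the points of $S\cap X_0$. Over the complement of $\Delta=F(S\cap X_0)$, the map $F$ is a smooth $T^3$-bundle.*

*iii) $\Delta$ lies in the plane $\{0\}\times\mathbf R^2$, within distance $\kappa$ of $\mathcal A$. It contains every point $a\in\mathcal A$ with $|a|<R$ at distance more than $\kappa$ from $\partial\mathcal A$.*

*iv) Outside a subset of $\Delta$ of area less than $\kappa$, each singular fibre has finitely many singular points.*

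By i), the monodromy around the three legs of $\Delta$ is that of the topological model $(F_0,\operatorname{Log}\circ\pi)$ of the negative vertex.

The method comes from Sikorav's work [S2], which builds on [G] and [HLS]. One linearizes the equation of a $J$-curve in the normal bundle, where in dimension 4 regularity can be automatic. One then follows the curve along a path of structures, under constraints which exclude bad degenerations.

The quotients of our fibres by the circle are tori with $c_1=0$. This is the borderline case where the criterion of [S2] fails and curves can be born or die. Here, however, two closed forms vanish on all complex lines. They account for the whole cokernel, so regularity is recovered. In place of the points fixed in [S2], we fix a flux.

Write $x=e^{r_1+i\varphi_1}$, $y=e^{r_2+i\varphi_2}$ and $T_a=\operatorname{Log}^{-1}(a)$. Call a Kähler form $\sigma$ on $Y$ *admissible* if $\int_{T_0}\sigma=0$ and its metric is uniformly equivalent to the flat metric $\sum(dr_j^2+d\varphi_j^2)$. The *flux* of a closed surface $L$ is the point $a(L)\in\mathbf R^2$ given by
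$$a_j(L)=\frac1{4\pi^2}\int_L r_j\,d\varphi_1\wedge d\varphi_2 .$$

**Theorem 2.** *Let $\sigma$ be admissible. For each $a\in\mathbf R^2$ there is exactly one special Lagrangian torus $L(\sigma,a)$ in $(Y,\sigma,\Omega_Y)$ which is homologous to $T_0$ and has flux $a$. These tori are the fibres of a smooth fibration $Y\to\mathbf R^2$.*

This fibres the nonzero levels of the moment map. At level zero the reduced form blows up along $S$, and the main difficulty is to show that limits of disjoint tori remain disjoint. The reduction to a Cauchy–Riemann equation, and the use of intersection numbers to separate fibres, are ideas of Joyce [J2], who applied them to graphs in flat space.

**Organization of the paper.** Section 2 relates special Lagrangian surfaces to $J$-curves. Section 3 proves Theorem 2. Section 4 studies a model of the degeneration along $S$. Section 5 constructs $\omega$, and section 6 proves Theorem 1.

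## 2. Special Lagrangian surfaces as $J$-curves

### 2.1. The structure $J_\sigma$

Write $\Omega_Y=\eta+i\theta$, so that
$$\eta=d\varphi_1\wedge d\varphi_2-dr_1\wedge dr_2,\qquad\theta=dr_2\wedge d\varphi_1-dr_1\wedge d\varphi_2 .$$
Let $\sigma$ be a Kähler form with metric $g$, and define $W>0$ by $\sigma\wedge\sigma=W^2\,\eta\wedge\eta$. At each point $(\sigma,W\eta,W\theta)$ is a quaternionic triple. Hence $W\eta=g(J_\sigma\cdot,\cdot)$ defines an almost complex structure $J_\sigma$, compatible with $\eta$ and with $c_1=0$. Its complex lines are the planes on which $\sigma=\theta=0$. Thus the smooth $J_\sigma$-curves are the special Lagrangian surfaces.

On such a surface $L$, and for any vector field $\xi$ along $L$, a computation in a unitary frame gives
$$\eta|_L=W^{-1}dA,\qquad \iota_\xi\sigma|_L=W*(\iota_\xi\theta|_L).\tag{1}$$
If $\xi$ is normal, $\iota_\xi\sigma|_L$ has norm $|\xi|$.

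### 2.2. Results which we use

Distances and balls in $Y$ refer to the flat metric.

(a) *Positivity* ([McD], [MW]). Distinct irreducible $J$-curves meet at isolated points, with positive indices. A simple torus with $c_1=0$ and self-intersection $0$ is embedded. A simple $J$-disc which is a smooth limit of embedded $J_n$-discs, with $J_n\to J$ smoothly, is embedded.

(b) *Compactness* [G]. If $J_n\to J$ smoothly, closed $J_n$-curves of fixed genus and bounded area in a compact set subconverge to a stable $J$-curve.

(c) *Monotonicity* [S1]. Suppose $g$ is within a factor $\Lambda$ of the flat metric on $B(p,r)$, with $r\le1$. Then a closed $J_\sigma$-curve through $p$ has $\eta$-area at least $c(\Lambda)r^2$ in this ball.

(d) *Limits in an open set* ([Si], [RT]). If $J_n\to J$ smoothly on an open set, proper $J_n$-curves of locally bounded area subconverge, as currents and locally in Hausdorff distance. The limit is a locally finite sum of irreducible $J$-curves with positive integer multiplicities. The convergence is smooth near smooth points of multiplicity one.

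(e) *Calibrated cycles* ([HL], [Si]). Calibrated 3-cycles of bounded volume subconverge to a calibrated cycle, as currents and locally in Hausdorff distance. Their volume in a small ball of radius $r$ is at most $Cr^3$. At each point of its support, a calibrated cycle has nonzero tangent cones.

(f) *Lagrangian intersections* [LS]. Two images of the zero section of $T^*T^2$ under Hamiltonian isotopies intersect.

## 3. Proof of Theorem 2

Let $\mathcal M(\sigma)$ be the set of $J_\sigma$-holomorphic tori in the class $[T_0]$. This class is primitive and has square zero. By (a), the elements of $\mathcal M(\sigma)$ are embedded and pairwise disjoint. Each has $\eta$-area $4\pi^2$. Each maps with degree one to $T_0$, so its inclusion in $Y$ is a homotopy equivalence.

### 3.1. Automatic regularity

**Proposition.** *Let $\sigma_\tau$ be a smooth family of Kähler forms near a torus $L$ in the class $[T_0]$, with $\int_L\sigma_\tau=0$. Suppose $L$ is special Lagrangian for $\sigma_0$. Then the pairs $(\tau,L')$ near $(0,L)$, with $L'$ special Lagrangian for $\sigma_\tau$, form a manifold with coordinates $(\tau,a(L'))$. For fixed $\tau$, these tori foliate a neighbourhood of $L$.*

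**Proof.** This is McLean's computation [McL]. Send a normal field $\xi$ of class $C^{1,1/2}$ to $(\exp_\xi^*\theta,\exp_\xi^*\sigma_\tau)$. Both forms are closed, so this map takes values in the pairs of $C^{0,1/2}$ two-forms with zero integral.

Put $\alpha=\iota_\xi\theta|_L$. By (1), the linearization in $\xi$ is
$$\alpha\mapsto(d\alpha,\ d(W*\alpha)).$$
By Hodge theory with weight $W$, it is onto the pairs with zero integral, and its kernel maps isomorphically to $H^1(L;\mathbf R)$.

Since $d(r_j\,d\varphi_1\wedge d\varphi_2)=\theta\wedge d\varphi_j$, the variation of the flux is
$$\delta a_j=\frac1{4\pi^2}\int_L\alpha\wedge d\varphi_j .\tag{2}$$
The classes of $d\varphi_1,d\varphi_2$ form a basis of $H^1(L;\mathbf R)$, so (2) is an isomorphism on the kernel. The implicit function theorem gives the first assertion.

A nonzero element of the kernel is locally $dh$ with $d(W*dh)=0$. Its zeros are isolated and have negative index, so on a torus it has none. This gives the second assertion. ∎

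### 3.2. The continuity argument

Let $\sigma_\tau$, $\tau\in[0,1]$, be the segment from the flat form to $\sigma$. Consider
$$\{(\tau,L):L\in\mathcal M(\sigma_\tau)\}\longrightarrow[0,1]\times\mathbf R^2,\qquad(\tau,L)\mapsto(\tau,a(L)).$$
By 3.1 this is a local homeomorphism. We show that it is proper.

The areas of the tori are bounded, so by (c) their diameters are bounded. Hence
$$|\operatorname{Log}p-a(L)|\le C\quad\text{for all }p\in L.\tag{3}$$
A sequence with bounded flux therefore subconverges to a stable curve of arithmetic genus one. Since $\pi_2(Y)=0$, every rational component is constant. Stability then forces the domain to be a smooth torus, so the limit lies in $\mathcal M(\sigma_\tau)$.

The map is thus a covering. For $\tau=0$ the tori $T_a$ are solutions and fill $Y$, so they are the only solutions. The covering has one sheet, which proves the existence and uniqueness of $L(\sigma,a)$.

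The map from the disjoint union of the $L(\sigma,a)$ to $Y$ is injective. It is a local diffeomorphism by 3.1 and proper by (3), so it is a diffeomorphism. ∎

*Remark.* Along a path with constant flux, (2) shows that $\alpha$ is exact. So $L(\sigma,a)$ is Hamiltonian isotopic to $T_a$ in $(Y,\theta)\cong T^*T^2$.

### 3.3. Speed of the tori

**Lemma.** *Let $\sigma_\tau$ be a smooth path of admissible forms with $\partial_\tau\sigma_\tau=d\gamma_\tau$, and put $L_\tau=L(\sigma_\tau,a)$. For every 2-form $\nu$,*
$$\Big|\frac d{d\tau}\int_{L_\tau}\nu\Big|\le4\pi^2\,\sup_{L_\tau}|\gamma_\tau|\ \sup_{L_\tau}\big(W|d\nu|\big),\tag{4}$$
*where the norms and $W$ are those of $\sigma_\tau$.*

**Proof.** Let $\xi$ be the normal velocity. We have $\iota_\xi\theta|_{L_\tau}=dh$ and $d(W*dh+\gamma_\tau)=0$ on $L_\tau$. Multiply by $h$ and integrate. Since $|\xi|=W|dh|$, (1) gives
$$\int|\xi|^2\eta\le\int|\xi|\,|\gamma_\tau|\,\eta .$$
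Hence $\int|\xi|\eta\le4\pi^2\sup|\gamma_\tau|$. The left side of (4) is $|\int\iota_\xi d\nu|$, which is at most $\int|\xi|\,W|d\nu|\,\eta$. ∎

**Corollary.** *Suppose that on $B(p,r)$, with $r\le1$, all the $\sigma_\tau$ are within a factor $\Lambda$ of the flat form, and that the initial torus misses this ball. If $\int\sup|\gamma_\tau|\,d\tau$ is smaller than a constant depending only on $\Lambda$ and $r$, then the final torus does not contain $p$.*

**Proof.** Apply (4) to $\eta$ multiplied by a bump function of the ball, and compare with (c). ∎

## 4. Curves near the fixed locus

### 4.1. The model

Fix $\varepsilon>0$, and normalize $d^c$ by $dd^c=\frac i2\partial\bar\partial$. On $\mathbf C^3$ consider
$$dd^c\big(\varepsilon|u|^2+\varepsilon|v|^2+|uv|^2+|s|^2\big),\qquad -i\,du\wedge dv\wedge ds .$$
The quotient of the level $|u|^2-|v|^2=2t$ by the circle is $\mathbf C^2$, with coordinates $(w,s)=(uv,s)$. It carries the volume form $\eta+i\theta=dw\wedge ds$ and the reduced form
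$$\sigma_t=\frac i2\Big(\big(1+\frac\varepsilon{2q}\big)dw\wedge d\bar w+ds\wedge d\bar s\Big),\qquad q=\sqrt{t^2+|w|^2}.\tag{5}$$
The computation is done in 5.2. Write $J_t$ for the associated structure. The $J_t$-curves lift to special Lagrangian threefolds. We call $\{w=0\}$ the *axis*.

The structures $J_t$ and the function $|w|$ are invariant under the group $G$ of maps
$$(w,s)\mapsto(e^{i\vartheta}w,\ e^{-i\vartheta}s+c).$$

By a *piece of radius $\rho$* we mean a compact set $Z$ which is the intersection of $\{|w|\le\rho\}$ with an embedded $J_t$-curve without boundary, where $t\neq0$. We put $\partial Z=Z\cap\{|w|=\rho\}$. Every component of $Z$ meets $\partial Z$, because $\eta$ is exact on $\mathbf C^2$.

### 4.2. A maximum principle

**Lemma.** *For each point $p$ of a piece $Z$ of radius $\rho$, there is $p'\in\partial Z$ with $|s(p')-s(p)|^2\le\rho^2+\varepsilon\rho$.*

**Proof.** The circle in $G$ which fixes $(0,s(p))$ preserves $\theta$. Its Hamiltonian for $\sigma_t$ is a constant multiple of
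$$H=|w|^2+\varepsilon(q-|t|)-|s-s(p)|^2 .$$
By (1), $d(W^{-1}*dH)=0$ on $Z$. Since $H(p)\ge0$, there is $p'\in\partial Z$ with $H(p')\ge0$. Finally $q-|t|\le|w|$. ∎

### 4.3. Tangent cones

Let $t_n\to0$, and let $Z_n$ be $J_{t_n}$-holomorphic pieces of radius $\rho$. Assume that they have bounded $\eta$-area and lie in a fixed bounded set. Let $p=(0,s_0)$ be a limit of points $p_n\in Z_n$.

By (e), the lifts of the $Z_n$ subconverge near $(0,0,s_0)$ to a calibrated cycle containing this point. Take a tangent cone there, along scales $\lambda_k\to0$. Choose $n_k$ growing so fast that $t_{n_k}/\lambda_k^2\to0$ and the rescaled lifts of $Z_{n_k}$ converge to the cone.

In the quotient, use the rescaled coordinates $(\varepsilon w/\lambda_k^2,\,(s-s_0)/\lambda_k)$, again written $(w,s)$. Let $\Gamma_k$ be the image of $Z_{n_k}$ in these coordinates, and $\Gamma$ the projection of the cone. Then $\Gamma_k\to\Gamma$ locally in Hausdorff distance.

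The set $\Gamma$ is invariant under $(w,s)\mapsto(\lambda^2w,\lambda s)$. It is the closure of its part $\Gamma^*$ off the axis, since the cone has no mass on the two-dimensional fixed set. By (d), $\Gamma^*$ is a $J$-curve for the form
$$\frac i2\Big(\frac{dw\wedge d\bar w}{2|w|}+ds\wedge d\bar s\Big).$$
Its singular points are isolated, so by dilation invariance there are none.

Circle-invariant cones were studied by Haskins [H] and Joyce [J2]. We need only the following dichotomy. Let $P_\vartheta=e^{i\vartheta}\mathbf R\times e^{-i\vartheta}\mathbf R$, oriented by $\eta$.

**Lemma.** *One of the following holds.*

*i) On some component of $\Gamma^*$, the argument of $w$ takes all values and $|s|^2\le C|w|$.*

*ii) $\Gamma$ is a finite union of planes $P_\vartheta$. For $k$ large, $\Gamma_k$ is homologous to a combination of these planes with positive coefficients, within a small neighbourhood of $\Gamma$ and modulo the exterior of the unit ball.*

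**Proof.** The surface $\Gamma^*$ is tangent to the dilation field $(2w,s)$, so it meets $\{|w|=1\}$ transversally. Parametrize a component of the intersection as $(e^{i\vartheta},s)$, and put $\zeta=\zeta_1+i\zeta_2=e^{i\vartheta}s$. The vanishing of the Kähler form and of $\theta$ reads
$$\dot\vartheta+\operatorname{Im}(\bar s\dot s)=0,\qquad 2\operatorname{Im}(e^{i\vartheta}\dot s)=\dot\vartheta\,\zeta_1 .$$
After a change of parameter, this is the system
$$\dot\vartheta=\zeta_2,\qquad\dot\zeta_1=1+\tfrac12\zeta_1^2-\zeta_2^2,\qquad\dot\zeta_2=\tfrac32\zeta_1\zeta_2 .$$
It has the first integral $\zeta_2(2+|\zeta|^2)^{-3/2}$. If this is nonzero on some component, then $\zeta$ is bounded and $\zeta_2$ stays away from zero there. This is case i).

Otherwise $\zeta_2=0$ on every component. Then $\Gamma^*$ is a finite union of half-planes $e^{i\vartheta}\mathbf R_{>0}\times e^{-i\vartheta}\mathbf R$. Retracting a neighbourhood of the polyhedron $\Gamma$, we see that $\Gamma_k$ is homologous to a relative cycle made of these half-planes. The coefficients are intersection numbers with small transverse discs, so they are the positive multiplicities given by (d).

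The only other half-plane with the same boundary line as that of angle $\vartheta$ is the one of angle $\vartheta+\pi$. Since we have a cycle, both occur with the same coefficient. This is case ii). ∎

### 4.4. Separation

**Proposition.** *Let $Z_n$ and $Z_n'$ be two sequences of pieces as in 4.3, with the same $t_n$ and $\rho$. Assume that $Z_n\cap Z'_n=\emptyset$ and that the distance from $\partial Z_n$ to $\partial Z_n'$ is bounded below. Then no point of the axis is the limit both of points $p_n\in Z_n$ and of points $p_n'\in Z_n'$.*

**Proof.** There is a connected neighbourhood $G_0$ of the identity in $G$, independent of $n$, such that $\partial Z_n\cap g\,\partial Z_n'=\emptyset$ for $g\in G_0$. Since $g$ preserves $|w|$, the intersection number of $Z_n$ and $gZ_n'$ is defined and constant on $G_0$. It is therefore zero. Both curves are $J_{t_n}$-holomorphic, and a common component would reach the boundary. So (a) gives
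$$Z_n\cap gZ_n'=\emptyset\qquad\text{for all }g\in G_0.\tag{6}$$

Suppose $p$ is a common limit on the axis. Apply 4.3 to both sequences, with the same $\lambda_k$ and $n_k$, to get $\Gamma$ and $\Gamma'$.

Assume first that $\arg w$ takes a common value $\vartheta$ on $\Gamma^*$ and $\Gamma'^*$. Each of them then has a point with $w=e^{i\vartheta}$. At these points take arbitrarily small discs inside $\{|w|=1\}$, transverse to $\Gamma$ and $\Gamma'$ respectively. For large $k$ the discs have nonzero intersection numbers with $\Gamma_k$ and $\Gamma_k'$.

In the original coordinates, we obtain points $z_k\in Z_{n_k}$ and $z'_k\in Z'_{n_k}$ tending to $p$, with
$$|w(z_k)|=|w(z_k')|\ne0,\qquad w(z_k)/w(z_k')\to1 .$$
The element of $G$ which sends $z'_k$ to $z_k$ tends to the identity. This contradicts (6).

Assume now that there is no common value. Then $\Gamma$ and $\Gamma'$ are both in case ii), and they have no common plane. Two distinct planes $P_\vartheta$ and $P_{\vartheta'}$ meet only at the origin, transversally and positively: the determinant of their frames is $\sin^2(\vartheta-\vartheta')$. So $\Gamma_k$ and $\Gamma_k'$ have a positive intersection number in the unit ball. This is impossible, since they are disjoint. ∎

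## 5. The Kähler form

We want a form which agrees with the model near $S$ and whose tori stay close to the $T_a$. Put $D_r=\{|\operatorname{Log}|\le r\}$, and choose $R$ with $\pi(K)\subset D_{R-1}$.

### 5.1. Flattening along $S$

Put $f=1+x+y$ and $s=x-y$, so that $\Omega_Y=df\wedge ds/(2xy)$. Near $S\cap D_{R+6}$ define
$$w=\int_0^f\frac{df}{2xy},$$
integrating with $s$ fixed. On a thin neighbourhood, $w/f$ is holomorphic and nowhere zero, $(w,s)$ are coordinates, and $\Omega_Y=dw\wedge ds$. For $\rho$ small, let $V_\rho$ be the part of this neighbourhood where $|w|<\rho$ and $|\operatorname{Log}|<R+5$.

Let $b:\mathbf R\to(0,\infty)$ equal $2e^{2r}$ on $[-R-6,R+6]$ and $1$ near infinity. The form
$$\sigma_{\rm tor}=\sum_j b(r_j)\,dr_j\wedge d\varphi_j$$
is admissible, and its tori are the $T_a$. On $D_{R+6}$ it equals $dd^c(|f|^2+|s|^2)$.

Let $\chi_1$ be a cutoff function equal to $1$ on $D_{R+4}$ and supported in the interior of $D_{R+5}$. Let $\beta_\delta$ be a logarithmic cutoff, equal to $1$ on $[0,\delta^2]$ and to $0$ on $[\delta,\infty)$, with $r|\beta_\delta'|+r^2|\beta_\delta''|\le C/|\log\delta|$. Put
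$$\sigma_\flat=\sigma_{\rm tor}+dd^c\phi,\qquad\phi=\chi_1\,\beta_\delta(|w|)\,(|w|^2-|f|^2).$$
On $V_{\delta^2}\cap D_{R+4}$ we have $\sigma_\flat=dd^c(|w|^2+|s|^2)$.

The function $|w|^2-|f|^2$ vanishes to second order on $S$. Hence, up to an error $O(1/|\log\delta|)$, the form $\sigma_\flat$ is a pointwise convex combination of $\sigma_{\rm tor}$ and $dd^c(|w|^2+|s|^2)$. It is therefore admissible for small $\delta$, with constants independent of $\delta$. Also $|d^c\phi|\le C\delta$.

By Corollary 3.3 we can fix $\delta$ so small that, for all $a$,
$$L^\flat_a:=L(\sigma_\flat,a)\subset\{|\operatorname{Log}-a|<\kappa/2\}.\tag{7}$$

### 5.2. The reduced forms

Choose a smooth function $\psi$ on $Y$ equal to $\log|w/f|$ on $V_\delta$, and put
$$m=\tfrac12e^\psi(|u|^2-|v|^2),\qquad\omega=\pi^*\sigma_\flat+\varepsilon\,dd^c\big(e^\psi(|u|^2+|v|^2)\big).$$
Fix $M>\max_K|m|$. The same formula defines a form on $\mathbf C^2\times Y$, which is positive on any given compact set when $\varepsilon$ is small. So for small $\varepsilon$, the form $\omega$ is Kähler on the compact set $\{|m|\le M\}\cap\pi^{-1}(D_{R+4})$. Its moment map is $\varepsilon m$, up to sign.

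For $t\ne0$ the level $\{m=t\}$ is a circle bundle over $Y$. For $t=0$ the circles over $S$ are collapsed to points. Put
$$\varrho=e^\psi|f|,\qquad q=\sqrt{t^2+\varrho^2},\qquad k_t=2q-2|t|\log(q+|t|)+2|t|\psi .$$

**Lemma.** *The reduced form at level $t$ is $\sigma_\flat+\varepsilon\,dd^ck_t$.*

**Proof.** By symmetry assume $t\ge0$. Put $A=e^\psi|u|^2$ and $A'=e^\psi|v|^2$, so that $AA'=\varrho^2$. Where $uv\ne0$,
$$d^c(A+A')=(A-A')\,d^c\log A+A'\,d^c\log\varrho^2 .$$
On the level, $A-A'=2t$ and $A'=\varrho^2/(q+t)$. The right side therefore restricts to the sum of the closed form $2t\,d^c\log|u|^2$ and of
$$\frac{d^c(\varrho^2)}{q+t}+2t\,d^c\psi=d^ck_t .\qquad∎$$

On $V_{\delta^2}\cap D_{R+4}$ we have $\varrho=|w|$, and $\psi$ is pluriharmonic. There the lemma gives exactly (5). Locally, multiplying $u$ and $v$ by $\sqrt{w/f}$ identifies $(X,\omega,\Omega)$ near $S$ with the model of 4.1.

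On $D_{R+4}$, the functions $k_t$ and their differentials are bounded uniformly for $0<|t|\le M$. Positivity of the reduced forms for one value of $\varepsilon$ gives $dd^ck_t\ge-C\sigma_\flat$.

Take a cutoff $\chi$ equal to $1$ on $D_{R+3}$ and supported in $D_{R+4}$. For $\varepsilon$ small and $0\le\tau\le\varepsilon$ it follows that
$$\sigma_{t,\tau}:=\sigma_\flat+\tau\,dd^c(\chi k_t)\ \ge\ \tfrac12\sigma_\flat .$$
For $t\ne0$ these forms are admissible. We write
$$\sigma_t=\sigma_{t,\varepsilon},\qquad L_{t,a}=L(\sigma_t,a).$$
Note that $L_{-t,a}=L_{t,a}$. From now on $|a|\le R+1$.

### 5.3. Position of the tori

**Proposition.** *Given $\rho>0$, for all sufficiently small $\varepsilon$ the torus $L_{t,a}$ lies within distance $C\rho$ of $L^\flat_a$, for all $t\neq0$ and all $a$. Here $C$ is independent of $\rho$. Moreover $L_{t,a}\to L_a^\flat$ smoothly away from $S$ as $\varepsilon\to0$, uniformly in $t$ and $a$.*

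**Proof.** We may assume that $\rho$ is small, in particular $\rho<\delta^2$, and that $\varepsilon\le\rho$. Follow the tori $L_\tau=L(\sigma_{t,\tau},a)$ for $\tau\in[0,\varepsilon]$. The primitive $d^c(\chi k_t)$ is uniformly bounded for all the $\sigma_{t,\tau}$.

On a neighbourhood of $Y\setminus V_\rho$ of size depending only on $\rho$, these forms are equivalent to the flat one, uniformly in $t$ and $\tau$. By Corollary 3.3, for $\varepsilon$ small every point of $L_\tau\setminus V_\rho$ is within distance $\rho$ of $L^\flat_a$.

Suppose $L_\tau\subset D_{R+3}$. Then $L_\tau\cap\overline V_\rho$ is a piece for the model, with $\tau$ in place of $\varepsilon$. By 4.2, each of its points is at distance $O(\rho)$ from a point of $L_\tau\setminus V_\rho$. So all of $L_\tau$ is within $C\rho$ of $L^\flat_a$, and by (7) it lies in $D_{R+2}$.

The tori depend continuously on $\tau$ and start in $D_{R+2}$. They therefore never leave $D_{R+2}$, and the first assertion follows. The second follows from (4), applied to forms supported away from $S$, and from (d). ∎

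We take $\varepsilon$ small enough that
$$L_{t,a}\subset\{|\operatorname{Log}-a|<\kappa\}.\tag{8}$$
One more smallness condition will appear in 6.4.

These tori lie where $\chi=1$. So for $t\ne0$
$$N_{t,a}=\{m=t\}\cap\pi^{-1}(L_{t,a})$$
is Lagrangian for $\omega$. The contraction of $\Omega$ with the generator of the circle is $\pi^*\Omega_Y$. Hence $N_{t,a}$ is special Lagrangian, with calibrated volume $8\pi^3$. It is a 3-torus, because $u$ or $v$ trivializes the circle bundle.

## 6. Proof of Theorem 1

### 6.1. Limits at level zero

Let $(t_n,a_n)\to(0,a)$ with $t_n\ne0$, and write $N_n$, $L_n$ for the corresponding tori. After passing to a subsequence, $N_n$ converges to a special Lagrangian cycle $N$, and $L_n$ converges in $Y\setminus S$ to a $J_{\sigma_0}$-holomorphic cycle $L$.

Since $S$ is a surface, (e) shows that $N_n$ has volume $O(r)$ within distance $r$ of $S$. Therefore
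$$\int_{L_n\cap V_\rho}\eta\le C\sqrt{\rho+|t_n|}.\tag{9}$$
In particular $\int_L\eta=4\pi^2$, and $N$ is the closure of the lift of $L$ to $\{m=0\}$.

We also note a consequence of (1) and (5). Near $S$ the norm of $dw$ for $\sigma_t$ is $O(1/W)$, and $|w|=O(1/W)$. Hence:

(∗) *A 2-form with bounded coefficients in $(w,s)$, whose coefficient of $ds\wedge d\bar s$ is $O(|w|)$, is bounded by $C\eta$ on every $J_{\sigma_t}$-curve near $S$, uniformly in $t$.*

**Proposition.** *The cycle $L$ is irreducible, has multiplicity one, and is smooth. It determines $a$.*

**Proof.** *Irreducibility.* Let $E$ be an irreducible component. Take a cutoff $\beta$ equal to $1$ near $0$ and supported in $[0,1)$, and put
$$\eta_\rho=\eta-d\big(\beta(|w|/\rho)\operatorname{Re}(w\,ds)\big).$$
This form vanishes near $S$. Truncate $E$ inside the region where $\eta_\rho=0$, and join its boundary to $S$ along segments $s=\text{const}$. We get an integral chain $c$ with boundary in $S$. By Stokes' theorem,
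$$\int_E\eta_\rho=\int_c\eta_\rho=\int_c\eta .$$

The map $H_1(S)\to H_1(Y)$ is an isomorphism, so $\partial c$ bounds in $S$. As $\eta|_S=0$, we obtain $\int_c\eta\in4\pi^2\mathbf Z$.

By (∗) and (9), $\int_E\eta_\rho\to\int_E\eta$ as $\rho\to0$. So $\int_E\eta$ is a positive multiple of $4\pi^2$. Since $\int_L\eta=4\pi^2$, we have $L=E$.

*Smoothness.* Let $p\in L$. Choose $r_0$ so that $L\cap B(p,r_0)$ consists of branches through $p$, smooth and disjoint away from $p$ and transverse to the spheres centred at $p$. Take $r\ll r_0$. For large $n$, the part of $L_n$ between the radii $r$ and $r_0$ consists of one annulus for each branch.

The inner boundary of such an annulus is contractible in $Y$, so it bounds a disc in $L_n$. Since $\pi_2(Y)=0$, this disc has $\eta$-area $O(r^2)$. It can therefore contain none of the annuli. So $L_n\cap B(p,r_0)$ is a disjoint union of embedded discs, one for each branch.

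There are no holomorphic spheres, so these discs converge smoothly in the interior to parametrizations of the branches. By (a) there is only one branch, and it is embedded.

*The flux.* Every 2-form on the open surface $S$ is exact. So we can add an exact form to $r_j\,d\varphi_1\wedge d\varphi_2$ to get a form $\nu_j$ whose pullback to $S$ vanishes. Then (∗) applies to $\nu_j$, and (9) gives
$$4\pi^2a_j=\lim\int_{L_n}\nu_j=\int_L\nu_j .\qquad∎$$

### 6.2. Comparison of two limits

**Proposition.** *Let $N$ and $N'$ be limits of $N_{t_n,a_n}$ and $N_{t_n,a_n'}$, with the same $t_n\to0$, where $a_n\to a$ and $a_n'\to a'$. If $a=a'$ they are equal. If $a\ne a'$ they are disjoint.*

**Proof.** We first show that they are equal or disjoint. Suppose $N\ne N'$. Then $L\ne L'$, so $L_n$ and $L_n'$ are distinct for large $n$. They belong to the same fibration, so they are disjoint.

The curves $L$ and $L'$ are irreducible. A common point would be an isolated intersection of positive index, and would persist for large $n$. So they do not meet in $Y\setminus S$.

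Fix $\rho<\delta^2$. The boundaries of the pieces $L_n\cap\overline V_\rho$ and $L'_n\cap\overline V_\rho$ then stay a definite distance apart. By 4.4, $N$ and $N'$ do not meet on $S$ either.

If $a\ne a'$, then $N\neq N'$ by 6.1, so they are disjoint.

Suppose $a=a'$. Translation of $(r_1,r_2)$ by $a_n-a_n'$ preserves $\theta$. By the remark in 3.2, both $L_n$ and the translate of $L_n'$ are Hamiltonian isotopic to $T_{a_n}$, so they meet by (f). Since $a_n-a'_n\to0$, the limits $N$ and $N'$ meet. Hence they are equal. ∎

### 6.3. The fibration

For $t>0$ we have $\partial_tk_t=2\psi-2\log(q+t)$. Near $S$, (5) gives $|dw|\le C\sqrt q$. So on $D_{R+2}$, in the metric of $\sigma_t$,
$$|d^c\partial_tk_t|\le Cq^{-1/2}\le Ct^{-1/2}.$$
This is integrable at $t=0$. By (4), $\int_{L_{t,a}}\nu$ has a limit as $t\to0$ for every $\nu$ with compact support in $Y\setminus S$. Therefore $N_{t,a}$ has a limit, which we call $N_{0,a}$. It is the same from both sides, because $L_{-t,a}=L_{t,a}$.

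By 6.2, $N_{t_n,a_n}\to N_{0,a}$ whenever $(t_n,a_n)\to(0,a)$ with $t_n\neq0$. A diagonal argument removes the restriction on $t_n$. Again by 6.2, the $N_{0,a}$ are pairwise disjoint.

Thus the $N_{t,a}$, for $|t|<M$ and $|a|\le R+1$, form a family of disjoint compact special Lagrangian cycles. The family is continuous both as currents and in Hausdorff distance.

These cycles cover
$$X_1=\{|m|<M,\ |\operatorname{Log}\circ\pi|<R+\tfrac12\}.$$
Indeed, let $t\ne0$. By (8), the connected set $\{|\operatorname{Log}|<R+\frac12\}$ contains $L_{t,0}$ and misses the tori with $|a|=R+1$. By Theorem 2 it is covered by the tori with $|a|<R+1$. The points with $m=0$ are limits of points with $m\neq0$, so they are covered too.

Define $F$ on $X_1$ by $F=(t,a)$ on $N_{t,a}$. It is bounded and has closed graph, so it is continuous. Put $X_0=F^{-1}(B)$. By (8), this open set contains $K$ and all the $N_{t,a}$ with $(t,a)\in B$. The continuity of the family makes $F:X_0\to B$ proper. So $F$ is a special Lagrangian fibration, and (8) gives i).

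### 6.4. The singular fibres

*Proof of ii).* The fibres are smooth away from $S$ by 6.1.

Suppose a fibre were smooth at a point of $S$. Its tangent cone would be a circle-invariant 3-plane, which contains a line of fixed points. In the notation of 4.3, $\Gamma^*$ would be connected and $\Gamma$ would contain a line of the axis. Both cases of Lemma 4.3 exclude this.

If $(t,a)\notin\Delta$, the quotient of the fibre is a smooth torus. For $t=0$ this follows from the compactness argument of 3.2, applied in $Y\setminus S$. Near this torus the reduced forms depend smoothly on $t$, because the action is free there. By 3.1, $F$ is a smooth submersion along the fibre. Being proper, it is a $T^3$-bundle over $B\setminus\Delta$.

*Proof of iii).* The first assertion follows from $m|_S=0$ and from i).

The map $\operatorname{Log}$ is a homeomorphism from $S\cap\{\operatorname{Im}x\ge0\}$ onto $\mathcal A$. Composing its inverse with $(F_1,F_2)$ gives a continuous map $h$ which moves points by at most $\kappa$. Suppose $|a|<R$ and the closed disc of radius $\kappa$ about $a$ lies in $\mathcal A$. Then $z\mapsto a+z-h(z)$ maps this disc to itself, so it has a fixed point by Brouwer's theorem. That point satisfies $h(z)=a$.

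*Proof of iv).* By Sard's theorem, $L^\flat_a$ is transverse to $S$ for almost every $a$. Before choosing $\varepsilon$, fix a compact set $Q$ of such values whose complement in $\{|a|<R\}$ has area less than $\kappa$.

There is $\rho>0$ such that, for $a\in Q$, the set $L_a^\flat\cap V_{2\rho}$ is a finite disjoint union of graphs $s=s_j(w)$ over the disc $|w|<2\rho$. By 5.3, for $\varepsilon$ small, $L_{t,a}\cap\overline V_\rho$ splits into the same number of pieces. The boundary of each piece is a graph over the circle $|w|=\rho$, with a Lipschitz constant independent of $t$.

Let $Z_t$ be one of these pieces, and let $Z_t+c$ be its translate by $c\ne0$ in the coordinate $s$ of the model. The two boundaries stay a definite distance apart.

The intersection number of $Z_t$ and $Z_t+c$ depends only on their boundaries. It is zero, because these boundaries also bound a graph over the disc and its translate, which are disjoint. Hence $Z_t\cap(Z_t+c)=\emptyset$.

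By 4.4, the limit of $Z_t$ as $t\to0$ cannot contain two points of the axis which differ by $c$. Since $c$ is arbitrary, each piece contributes at most one singular point to $N_{0,a}$. This proves iv), and Theorem 1. ∎

**Comments.** The form $\omega$ is not Ricci-flat, and the theorem says nothing about compact threefolds. To treat an arbitrary circle-invariant metric, such as that of [L], the main missing step is a proof of 4.4 which does not use the symmetry group $G$. Joyce's picture also predicts that the general singular fibre has exactly two singular points, each modelled on the Harvey–Lawson cone. We prove only the finiteness statement iv).

## References

[A] D. Auroux, *Special Lagrangian fibrations, wall-crossing, and mirror symmetry*, Surveys in Diff. Geom. **13** (2009), 1–47.

[AAK] M. Abouzaid, D. Auroux and L. Katzarkov, *Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces*, Publ. Math. IHÉS **123** (2016), 199–282.

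[CJL] T. Collins, A. Jacob and Y.-S. Lin, *Special Lagrangian submanifolds of log Calabi–Yau manifolds*, Duke Math. J. **170** (2021), 1291–1375.

[CM] R. Castaño-Bernard and D. Matessi, *Lagrangian 3-torus fibrations*, J. Diff. Geom. **81** (2009), 483–573.

[EnM] P. Engel and M. Mauri, *Hyperkähler SYZ conjecture*, preprint arXiv:2610.12277.

[EvM] J. Evans and M. Mauri, *Constructing local models for Lagrangian torus fibrations*, Ann. H. Lebesgue **4** (2021), 537–570.

[G] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. **82** (1985), 307–347.

[Go] E. Goldstein, *Calibrated fibrations on noncompact manifolds via group actions*, Duke Math. J. **110** (2001), 309–343.

[Gr1] M. Gross, *Topological mirror symmetry*, Invent. Math. **144** (2001), 75–137.

[Gr2] M. Gross, *Examples of special Lagrangian fibrations*, in: *Symplectic geometry and mirror symmetry (Seoul, 2000)*, World Scientific, 2001, 81–109.

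[H] M. Haskins, *Special Lagrangian cones*, Amer. J. Math. **126** (2004), 845–871.

[HL] R. Harvey and H. B. Lawson, *Calibrated geometries*, Acta Math. **148** (1982), 47–157.

[HLS] H. Hofer, V. Lizan and J.-C. Sikorav, *On genericity for holomorphic curves in four-dimensional almost-complex manifolds*, J. Geom. Anal. **7** (1997), 149–159.

[J1] D. Joyce, *Singularities of special Lagrangian fibrations and the SYZ conjecture*, Comm. Anal. Geom. **11** (2003), 859–907.

[J2] D. Joyce, *U(1)-invariant special Lagrangian 3-folds I, II, III*, Adv. Math. **192** (2005), 35–182.

[L] Y. Li, *SYZ geometry for Calabi–Yau 3-folds: Taub-NUT and Ooguri–Vafa type metrics*, Mem. Amer. Math. Soc. **292** (2023).

[LS] F. Laudenbach and J.-C. Sikorav, *Persistance d'intersection avec la section nulle au cours d'une isotopie hamiltonienne dans un fibré cotangent*, Invent. Math. **82** (1985), 349–357.

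[McD] D. McDuff, *The local behaviour of holomorphic curves in almost complex 4-manifolds*, J. Diff. Geom. **34** (1991), 143–164.

[McL] R. McLean, *Deformations of calibrated submanifolds*, Comm. Anal. Geom. **6** (1998), 705–747.

[MW] M. Micallef and B. White, *The structure of branch points in minimal surfaces and in pseudoholomorphic curves*, Ann. of Math. **141** (1995), 35–85.

[RT] T. Rivière and G. Tian, *The singular set of J-holomorphic integral currents*, J. reine angew. Math. **570** (2004), 47–87.

[S1] J.-C. Sikorav, *Some properties of holomorphic curves in almost complex manifolds*, in: *Holomorphic curves in symplectic geometry*, Progress in Math. **117**, Birkhäuser, 1994, 165–189.

[S2] J.-C. Sikorav, *The gluing construction for normally generic J-holomorphic curves*, arXiv preprint, February 2001.

[Si] L. Simon, *Lectures on geometric measure theory*, Australian National University, 1983.

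[SYZ] A. Strominger, S.-T. Yau and E. Zaslow, *Mirror symmetry is T-duality*, Nuclear Phys. B **479** (1996), 243–259.
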